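# Centralizers, collisions and the bicontinuity of the Dixmier map

Claude

*Autonomous unpublished manuscript*

**Abstract.** For a solvable Lie algebra $\mathfrak g$ over an algebraically closed field of characteristic 0, the Dixmier map is a continuous bijection from the space of coadjoint orbits to the primitive spectrum of $U(\mathfrak g)$. It has long been conjectured to be a homeomorphism. Conze proved this for nilpotent $\mathfrak g$, and Mathieu proved it on each stratum of orbits of fixed dimension. We prove the conjecture for all solvable Lie algebras. As a consequence, over any field of characteristic 0, the prime spectrum of $U(\mathfrak g)$ is homeomorphic to the Poisson prime spectrum of $S(\mathfrak g)$.

## Introduction

In [Di1], J. Dixmier attached a primitive ideal $I(f)\subset U(\mathfrak g)$ to each linear form $f$ on a solvable Lie algebra $\mathfrak g$, by an algebraic version of Kirillov's orbit method. Work of Conze, Duflo, Vergne and Rentschler showed that this gives a continuous bijection
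$$\mathfrak g^*/G\to\operatorname{Prim}U(\mathfrak g),$$
where $G$ is the adjoint algebraic group (see [BGR], [R], [Di2]). The conjecture that this map is a homeomorphism goes back to the 1970s; see [G] for a survey.

Conze proved the conjecture for nilpotent Lie algebras ([C]). Mathieu proved that the map is a homeomorphism on each stratum formed by the orbits of a given dimension ([M]). To our knowledge this is the best general result so far. It leaves open how the strata fit together. The analogous statement for unitary duals of exponential Lie groups, which concerns other topologies, is due to Leptin and Ludwig ([LL]).

Here we prove the conjecture (Theorem 2.1). It amounts to the implication
$$\bigcap_{f'\in Z}I(f')\subset I(f)\quad\Longrightarrow\quad f\in Z \tag{1}$$
for every closed $G$-stable subset $Z\subset\mathfrak g^*$.

Our inductive step resembles the central argument of Alekseev, Enriquez and Torossian ([AET], Section 4). They control a correspondence between a group and its linear model by placing it in a tower and replacing one marked point by two colliding ones. What makes this work is a centralizer computation: the centralizer of $t_{ij}$ in the infinitesimal braid algebra $\mathfrak t_n$ is $\mathfrak t_{n-1}$, with $t_{ij}$ adjoined as a central element. No associator appears below, and no theorem of [AET] is needed.

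Our tower consists of all algebraic families of solvable Lie algebras. Letting the Lie algebra vary is the idea behind the "variable groups" of [LL]. The role of $t_{ij}$ is played by an element $y$ on which the Lie algebra acts by affine vector fields. As in Mackey's little group method, the centralizer of $y$ is the enveloping algebra of a smaller family, with $y$ as a new parameter. The two Dixmier maps correspond after a shift by half the divergence.

This reduction gives (1) except where the zeros of two of the vector fields collide. There we blow up, which inserts a projective line. At the point at infinity of this line, the centralizer supplies an equation for the coordinate on the line. The equation allows us to eliminate that coordinate, although it is not central. Central parameters are eliminated by a noncommutative form of the theorem that projective morphisms are closed.

## 1. Preliminary results

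This section collects what we need on the Dixmier map and introduces families. The field $k$ is algebraically closed of characteristic 0. Lie algebras over a field are finite dimensional, varieties are reduced, and points are closed points.

### 1.1. The Dixmier map

Let $\mathfrak g$ be solvable. Let $G(\mathfrak g)$ be the smallest algebraic subgroup of $\operatorname{Aut}(\mathfrak g)$ whose Lie algebra contains $\operatorname{ad}\mathfrak g$. It is connected. A subspace of $U(\mathfrak g)$ or $S(\mathfrak g)$ is $G(\mathfrak g)$-stable iff it is $\operatorname{ad}\mathfrak g$-stable. Orbits are always orbits of this group.

For $f\in\mathfrak g^*$, let $\mathfrak g(f)$ be the kernel of the form $f([\cdot,\cdot])$. A *polarization* of $f$ is a subalgebra $\mathfrak p$ which is a maximal isotropic subspace for this form. Let $M(f,\mathfrak p)$ be the $\mathfrak g$-module induced from the character $f+\frac12\operatorname{tr}_{\mathfrak g/\mathfrak p}$ of $\mathfrak p$, and let $\mathbf 1$ be its canonical generator. We use the following known results.

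* **(P1)** Every $f$ has a polarization. The annihilator $I(f)$ of $M(f,\mathfrak p)$ is primitive and does not depend on $\mathfrak p$ ([Di2], §§1.12, 6.1).
* **(P2)** The map $f\mapsto I(f)$ induces a continuous bijection $\mathfrak g^*/G(\mathfrak g)\to\operatorname{Prim}U(\mathfrak g)$, for the quotient of the Zariski topology and the Jacobson topology ([Di2], Chapter 6).
* **(P3)** The ring $U(\mathfrak g)/I(f)$ is a noetherian domain, and its skew field of fractions has center $k$ ([Di2], §§3.7, 4.5).

**Lemma 1.1.**

1) *An $\operatorname{ad}\mathfrak g$-stable subspace of $U(\mathfrak g)$ which kills $\mathbf 1$ is contained in $I(f)$.*

2) *If $f$ vanishes on an ideal $\mathfrak i$, then $I(f)$ is the preimage of the corresponding ideal of $U(\mathfrak g/\mathfrak i)$. If $z\in\mathfrak g$ is central, then $z-f(z)\in I(f)$.*

3) *Let $\mathfrak m\supset\mathfrak g(f)$ be a subalgebra of codimension 1. Every polarization $\mathfrak p$ of $f|_{\mathfrak m}$ is a polarization of $f$. The $\mathfrak m$-module $U(\mathfrak m)\mathbf 1$ is $M(f|_{\mathfrak m},\mathfrak p)$ twisted by $\frac12\operatorname{tr}_{\mathfrak g/\mathfrak m}$.*

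4) *If $\mathfrak h$ is an ideal of codimension 1, then $I(f)\cap U(\mathfrak h)=\bigcap_{g\in G(\mathfrak g)}I(gf|_{\mathfrak h})$.*

*Proof.* Such a subspace $V$ satisfies $VU(\mathfrak g)=U(\mathfrak g)V$, which gives 1). In 2), $\mathfrak i$ and $z$ lie in every polarization and act trivially on $\mathfrak g/\mathfrak p$, so the claims follow from 1). Statement 3) follows from a dimension count and the PBW theorem.

For 4), let $\mathfrak p$ be the Vergne polarization attached to a flag of ideals through $\mathfrak h$. Then $\mathfrak p\cap\mathfrak h$ is a polarization of $f|_{\mathfrak h}$ ([Di2], §1.12), and $U(\mathfrak h)\mathbf 1=M(f|_{\mathfrak h},\mathfrak p\cap\mathfrak h)$. So the left side lies in $I(f|_{\mathfrak h})$. Being $G(\mathfrak g)$-stable, it lies in the right side. The opposite inclusion follows from 1). □

### 1.2. Families

Let $S$ be an affine variety and $C=k[S]$. A *family of rank $n$* over $S$ is a $C$-Lie algebra $L$, projective of rank $n+1$, with solvable fibers $L_s$, together with a nowhere vanishing central element $z$. We set
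$$U=U_C(L)/(z-1),\qquad \mathcal O=S_C(L)/(z-1).$$
From now on we impose $z=1$ in the enveloping algebra of every Lie algebra containing $z$, without changing notation.

The Poisson algebra $\mathcal O$ is the coordinate ring of
$$X=\{(s,f)\mid s\in S,\ f\in L_s^*,\ f(z)=1\}.$$
For $x=(s,f)\in X$, let $I(x)\subset U$ be the preimage of $I(f)$. By (P3), $U/I(x)$ is a domain. For $Y\subset X$, we set $I(Y)=\bigcap_{x\in Y}I(x)$.

The ring $U$ is noetherian. It is an almost normalizing extension of $C$, so it satisfies the Nullstellensatz ([MR], Theorem 9.4.21). This means that its prime ideals are intersections of primitive ideals, and that endomorphisms of its simple modules are scalars. Together with (P2), this gives:

* **(N)** Let $J$ be an ideal of $U$. If $r\in U$ lies in every $I(x)$ containing $J$, then a power of $r$ lies in $J$.

### 1.3. Stable subsets and $U$-closed subsets

The *orbit* of $(s,f)$ is $\{s\}\times G(L_s)f$. A closed subset of $X$ is *stable* if it is a union of orbits, or equivalently if its ideal in $\mathcal O$ is Poisson. The closure of a union of orbits is stable. The irreducible components of a stable closed set are stable, since in characteristic 0 a derivation preserving an ideal preserves its minimal primes.

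We call $Y\subset X$ *$U$-closed* if $I(Y)\not\subset I(x)$ for every $x\notin Y$. Since the $I(x)$ are prime, finite unions of $U$-closed sets are $U$-closed.

This notion is local on $S$. Indeed, let $h\in C$ be nonzero at $x$, and suppose that $d\in U[h^{-1}]$ separates $x$ from the part of $Y$ where $h\ne0$. For large $m$, the element $h^md$ lifts to an element of $hU$, which separates $x$ from $Y$. So the notion makes sense over any base variety. Moreover, a subset lying over a closed subvariety of $S$ is $U$-closed iff it is so for the restricted family.

For an irreducible stable closed set $Z$, define the *generic ideal*
$$\mathcal I(Z)=\{d\in U\mid d\in I(x)\text{ for all $x$ in some dense open subset of }Z\}.$$

**Lemma 1.2.** *There is a stable closed set $Z^\flat\subsetneq Z$ such that $\mathcal I(Z)\cap I(Z^\flat)\subset I(Z)$.*

*Proof.* The set of $x\in Z$ with $\mathcal I(Z)\not\subset I(x)$ is a union of orbits. It misses a dense open subset of $Z$, because $\mathcal I(Z)$ is finitely generated. Let $Z^\flat$ be its closure. □

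## 2. The main results

### 2.1. The map $\mathfrak g^*/G\to\operatorname{Prim}U(\mathfrak g)$

**Theorem 2.1.** *For every solvable Lie algebra $\mathfrak g$ over $k$, the Dixmier map $\mathfrak g^*/G(\mathfrak g)\to\operatorname{Prim}U(\mathfrak g)$ is a homeomorphism.*

In particular, $I(f)\subset I(f')$ iff $f'$ lies in the closure of the orbit of $f$.

**Corollary 2.2.** *Let $\mathfrak g$ be a solvable Lie algebra over any field of characteristic 0. The Dixmier map induces an isomorphism of ordered sets from the radical Poisson ideals of $S(\mathfrak g)$ to the semiprime ideals of $U(\mathfrak g)$. It restricts to a homeomorphism from the Poisson prime spectrum of $S(\mathfrak g)$ to $\operatorname{Spec}U(\mathfrak g)$.*

### 2.2. The statement for families

Both results follow from the next one, which is suited to induction.

**Theorem 2.3.** *For every family, every stable closed subset of $X$ is $U$-closed.*

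### 2.3. Plan of the proofs

Section 3 shows that the base of a family may be modified by a projective morphism. In Section 4 we construct the centralizer family and carry out the inductive step away from collisions. Collisions are treated in Section 5, and the proofs are completed in Section 6. Appendix A contains a lemma on bimodules.

## 3. Projective changes of base

**Proposition 3.1.** *Let $\tilde S\to S$ be a projective morphism, and let $p:\tilde X\to X$ be the corresponding map for the pulled back family. If $Y\subset\tilde X$ is $U$-closed, then so is $p(Y)$.*

*Proof.* By Subsection 1.3, we may assume that $\tilde S=S\times\mathbb P^m$, so that $\tilde X=X\times\mathbb P^m$. Let $V_d$ be the space of forms of degree $d$ in $k[T_0,\dots,T_m]$, and set
$$\mathcal J_d=\{F\in U\otimes V_d\mid F(\tau)\in I(x')\text{ for all }(x',\tau)\in Y\}.$$
This is a $U$-bimodule.

Let $x\notin p(Y)$ and $P=I(x)$. For each $\tau\in\mathbb P^m$ there are $d$ and $F\in\mathcal J_d$ with $F(\tau)\notin P$. To find $F$, separate $(x,\tau)$ from $Y$ over a chart $T_i\neq0$, homogenize, and multiply by $T_i$.

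Let $D$ be the skew field of fractions of $U/P$. Let $E_d\subset D\otimes V_d$ be the left $D$-span of the image of $\mathcal J_d$. Right multiplication by a nonzero element of $U/P$ is an injective $D$-linear endomorphism of $E_d$, hence a bijection. So $E_d$ is a $D$-bimodule. As $D$ has center $k$, we get $E_d=D\otimes\mathfrak j_d$ for a subspace $\mathfrak j_d\subset V_d$.

The $\mathfrak j_d$ form a homogeneous ideal with no zero in $\mathbb P^m$, so $\mathfrak j_d=V_d$ for some $d$. Clearing denominators, we find $r\in U\setminus P$ with
$$r\otimes V_d\subset\mathcal J_d+P\otimes V_d.$$
The bimodule $M=(U\otimes V_d)/\mathcal J_d$ is generated by the monomials, which commute with $U$. It satisfies $(UrU)M\subset PM$. By Lemma A.1, some $r'\notin P$ annihilates $M$. Then $r'T_i^d\in\mathcal J_d$ for all $i$, which says that $r'\in I(p(Y))$. □

## 4. The centralizer of $y$

### 4.1. The action on a line

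In Sections 4 and 5, $S$ is irreducible and $L$ is a family of rank $n$. We assume that $L$ has a basis containing $z$ and an element $y$ such that
$$[\xi,y]=\lambda(\xi)y+\gamma(\xi)z\qquad(\xi\in L),\tag{2}$$
where $\lambda,\gamma:L\to C$ are linear. The domains $U$ and $\mathcal O$ are then free over $C[y]=k[S\times\mathbb A^1]$. Let $\varpi:X\to S\times\mathbb A^1$ be the map $(s,f)\mapsto(s,f(y))$.

Set $\vartheta(\xi)=\lambda(\xi)y+\gamma(\xi)\in C[y]$, and let $\mathfrak a\subset C[y]$ be the ideal generated by $\vartheta(L)$. Then $\operatorname{ad}\xi$ acts on $C[y]$ by the vector field $\theta_\xi=\vartheta(\xi)\partial_y$, whose divergence is $\lambda(\xi)$. The Jacobi identity gives
$$\vartheta([\xi,\xi'])=\lambda(\xi')\vartheta(\xi)-\lambda(\xi)\vartheta(\xi'),\qquad\lambda([\xi,\xi'])=0.\tag{3}$$

We say that $x=(s,f)$ is *moving* if $f([L_s,y])\ne0$. Every $f$ has a polarization containing $y$. If $x$ is not moving, this holds because $y\in L_s(f)$. If $x$ is moving, apply Lemma 1.1, 3) to $\ker f([\cdot,y])$, which is a subalgebra by (3). For such a polarization we have $y\mathbf 1=f(y)\mathbf 1$, since $(\operatorname{ad}y)^2=0$. Hence
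$$h\in C[y],\quad h(\varpi(x))\neq0\quad\Longrightarrow\quad h\notin I(x).\tag{4}$$

For the rest of Sections 4 and 5, we assume that $\mathfrak a\neq0$, and we fix an irreducible stable closed set $Z$ such that $\varpi(Z)$ is dense. By (4) and (P3),
$$d\in U,\quad 0\ne h\in C[y],\quad dh\in\mathcal I(Z)\quad\Longrightarrow\quad d\in\mathcal I(Z).\tag{5}$$

### 4.2. The morphism $U'\to U_A$

A *chart* is a finitely generated algebra $A$ with $C[y]\subset A\subset\operatorname{Frac}C[y]$, which is stable under the $\theta_\xi$ and in which $\mathfrak a$ generates a principal ideal $\epsilon A$. Let $S'$ be the variety with coordinate ring $A$.

Extend $\vartheta$, $\lambda$ and the bracket $A$-linearly to $L\otimes_CA$. Then $\ell=\vartheta/\epsilon$ is a surjective linear form, so $\mathfrak m=\ker\ell$ is a direct summand. By (3),
$$\ell([m,\xi])=-\lambda(m)\ell(\xi)\qquad(m\in\mathfrak m).\tag{6}$$
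Thus $\mathfrak m$ is a subalgebra, acting on $(L\otimes A)/\mathfrak m$ by $-\lambda$. By (2), the element $y\otimes1-z\otimes y$ spans an ideal of $\mathfrak m$. The quotient
$$L'=\mathfrak m/A(y\otimes1-z\otimes y)$$
is a family of rank $n-2$ over $S'$. We denote the objects attached to it by $U',\mathcal O',X',I'$.

Since $[\xi,h]=\theta_\xi(h)$ for $h\in A$, the space $U_A=UA\simeq U\otimes_{C[y]}A$ is a subring of $\operatorname{Frac}U$. Likewise $\mathcal O_A=\mathcal O\otimes_{C[y]}A$ is a Poisson subalgebra of $\operatorname{Frac}\mathcal O$. It is the coordinate ring of $X_A=S'\times_{S\times\mathbb A^1}X$, whose points we write $(\sigma,f)$. The map
$$q:X_A\to X',\qquad(\sigma,f)\mapsto(\sigma,f|_{\mathfrak m_\sigma})$$
is isomorphic to the projection $X'\times\mathbb A^1\to X'$.

**Proposition 4.1.** *The map $q$ is Poisson. There is an algebra morphism $\phi:U'\to U_A$, equal to the identity on $A$, such that*
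$$\phi\Big(\sum_i\xi_i\otimes h_i\Big)=\sum_i\big(\xi_i+\tfrac12\lambda(\xi_i)\big)h_i\qquad\text{for }\sum_i\xi_i\otimes h_i\in\mathfrak m.$$

*Proof.* For $m=\sum\xi_i\otimes h_i$, set $\psi(m)=\sum\xi_ih_i\in U_A$. If $m\in\mathfrak m$, then $\sum h_i\theta_{\xi_i}=0$, so $\psi(m)$ commutes with $A$. If also $m'=\sum\xi_j\otimes h'_j\in\mathfrak m$, then
$$[\psi(m),\psi(m')]=\sum_{i,j}[\xi_i,\xi_j]h_ih'_j-\sum_{i,j}\xi_i\,\theta_{\xi_j}(h_i)h'_j=\psi([m,m']).$$
Moreover $\psi(z\otimes1)=1$ and $\psi(y\otimes1-z\otimes y)=0$. Adding $\lambda/2$ preserves these properties, by (3) and $\lambda(y)=\lambda(z)=0$. The same computation in $\mathcal O_A$ shows that $q$ is Poisson. □

By the PBW theorem, $\phi(U')$ is the whole centralizer of $y$ in $U_A$. We will only use that it is contained in it.

Let $B\subset U'$ be the subalgebra generated by $C[y]$ and the image of $\mathfrak m\cap(L\otimes C[y])$. Then $\phi(B)\subset U$. For each $b\in U'$ there is a nonzero $h\in C[y]$ with $bh\in B$.

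**Lemma 4.2.** *Let $\sigma\in S'$ lie over $s\in S$.*

1) *Let $(\sigma,f)\in X_A$ with $(s,f)$ moving, and let $\mathfrak p$ be a polarization of $f$ containing $y$. For $b\in B$, the element $\phi(b)$ kills $U(\mathfrak m_\sigma)\mathbf 1\subset M(f,\mathfrak p)$ iff $b\in I'(q(\sigma,f))$.*

2) *Suppose that the maximal ideal of $\sigma$ is stable under the $\theta_\xi$, and that $\lambda(\mathfrak m_\sigma)=0$. Then $\bar L_\sigma=L_s/k(y-y(\sigma)z)$ is a Lie algebra containing $L'_\sigma$ as an ideal of codimension 1. The natural map on $U$ and evaluation on $A$ extend to a morphism $\operatorname{ev}_\sigma:U_A\to U(\bar L_\sigma)$. For $b\in U'$, the element $\operatorname{ev}_\sigma\phi(b)$ is the value $b(\sigma)\in U(L'_\sigma)$.*

*Proof.* 1) Here $\mathfrak m_\sigma=\ker f([\cdot,y])$ contains $\mathfrak p$. By Lemma 1.1, 3) and (6), $U(\mathfrak m_\sigma)\mathbf 1$ is $M(f|_{\mathfrak m_\sigma},\mathfrak p)$ twisted by $-\lambda/2$. By Lemma 1.1, 2), the ring $C[y]$ acts on it by evaluation at $\sigma$. The shift in $\phi$ cancels the twist. So $\phi(b)$ acts on it as $b(\sigma)$ acts on $M(f|_{\mathfrak m_\sigma},\mathfrak p)$.

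2) Each $\vartheta(\xi)=\theta_\xi(y-y(\sigma))$ vanishes at $\sigma$, so $y-y(\sigma)z$ spans an ideal of $L_s$. By (6), $\mathfrak m_\sigma$ is an ideal too. The left ideal of $U_A$ generated by the maximal ideal of $\sigma$ is two-sided, with quotient $U(\bar L_\sigma)$. The last assertion holds on generators because $\lambda(\mathfrak m_\sigma)=0$. □

### 4.3. Transfer of equations

Choose a dense open set $\Omega\subset S\times\mathbb A^1$ over which $S'\to S\times\mathbb A^1$ is an isomorphism and $\epsilon$ does not vanish. Let $Z_A$ be the closure of $Z\cap\varpi^{-1}(\Omega)$ in $X_A$. Its image in $X$ lies in $Z$.

**Proposition 4.3.** *We have $Z_A=q^{-1}(Z')$ for a stable closed set $Z'\subset X'$, and*
$$\phi\big(B\cap I'(Z')\big)\subset\mathcal I(Z).$$

*Proof.* The automorphisms $\exp(c\operatorname{ad}y)$, $c\in k$, move $f$ along the line $f+k\,f([\cdot,y])$. Over $\Omega$ this line is a fiber of $q$. Taking closures gives $Z_A=q^{-1}(Z')$ with $Z'$ closed. The ideal of $Z_A$ is obtained from that of $Z$ by localization and contraction, so it is Poisson. Since $q$ is Poisson, $Z'$ is stable.

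Let $b\in B\cap I'(Z')$ and $(s,f)\in Z\cap\varpi^{-1}(\Omega)$. Let $d$ be the image of $\phi(b)$ in $U(L_s)$, and let $\mathfrak p$ be a polarization of $f$ containing $y$.

For $g$ in a dense open subset of $G(L_s)$, the point $(s,gf)$ again lies in $Z\cap\varpi^{-1}(\Omega)$. The polarization $g\mathfrak p$ contains $y$, because $g$ preserves $ky+kz$. By Lemma 4.2, 1), $d$ kills the generator of $M(gf,g\mathfrak p)$. Equivalently, $g^{-1}d$ kills the generator of $M(f,\mathfrak p)$.

By density this holds for all $g\in G(L_s)$. Applying Lemma 1.1, 1) to the span of the $g^{-1}d$, we get $d\in I(f)$. □

### 4.4. Points where $\mathfrak a$ is principal

**Proposition 4.4.** *Assume Theorem 2.3 in rank $<n$. Let $x\in X$ be such that $\mathfrak a$ is principal near $\varpi(x)$. If $\mathcal I(Z)\subset I(x)$, then $x\in Z$.*

*Proof.* Suppose that $x=(s,f)\notin Z$. Set $\sigma=\varpi(x)$, and take a chart $A=C[y][h_0^{-1}]$ with $h_0(\sigma)\neq0$. Then $q(\sigma,f)\notin Z'$, so there is $b\in I'(Z')$ with $b\notin I'(q(\sigma,f))$. Multiplying by a power of $h_0$, we may assume $b\in B$. Then $\phi(b)\in\mathcal I(Z)$ by Proposition 4.3, and it suffices to show that $\phi(b)\notin I(x)$.

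If $x$ is moving, this follows from Lemma 4.2, 1).

Otherwise $\epsilon(\sigma)=0$. Since $\theta_\xi(A)\subset\epsilon A$, the maximal ideal of $\sigma$ is stable. Differentiating $\vartheta(\xi)=\epsilon\ell(\xi)$ with respect to $y$ gives $\lambda_s=(\partial_y\epsilon)(\sigma)\,\ell_\sigma$, so $\lambda(\mathfrak m_\sigma)=0$. By Lemma 4.2, 2), the image of $\phi(b)$ in $U(\bar L_\sigma)$ is $b(\sigma)$, which is not in $I(f|_{L'_\sigma})$. By Lemma 1.1, 2) and 4), we get $\phi(b)\notin I(x)$. □

## 5. The collision of two points

In this section we assume moreover that $L=\mathfrak c\oplus Ca\oplus Ce$, with
$$[\mathfrak c,y]=0,\qquad[a,y]=\alpha y,\qquad[e,y]=\alpha tz,\qquad\alpha,t\in C\setminus\{0\}.\tag{7}$$
Then $\mathfrak a=\alpha\cdot(y,t)$. The vector fields $\theta_a$ and $\theta_{a+e}$ vanish at $y=0$ and $y=-t$, and these points collide when $t=0$. Set
$$X_0=\{(s,f)\in X\mid t(s)=0,\ f(y)=0\},\qquad Z_0=Z\cap X_0.$$
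These are stable closed sets, and $Z_0\ne Z$. We also set $\mathfrak h=\mathfrak c\oplus Ce=\ker\lambda$. It contains $y$, $z$ and $[L,L]$.

**Proposition 5.1.** *Assume Theorem 2.3 in rank $<n$, and assume that $Z_0$ is $U$-closed. If $x\in X_0$ and $\mathcal I(Z)\subset I(x)$, then $x\in Z$.*

We argue by contradiction. Throughout this section, we fix $x\in X_0\setminus Z$ with $\mathcal I(Z)\subset I(x)$.

### 5.1. The two charts of the blow-up

Set $u=y/t$ and $v=t/y$.

The lattice $L_1=L+Cu\subset L[t^{-1}]$ is a family of rank $n$, with
$$[\mathfrak c,u]=0,\qquad[a,u]=\alpha u,\qquad[e,u]=\alpha z.$$
We denote the objects attached to it by $U_1,X_1,I_1$. We have $U\subset U_1=\sum_iUu^i$. Restriction of linear forms gives a map $\pi:X_1\to X$, which is an isomorphism over $\{t\neq0\}$. Let $Z_1$ be the closure of $Z\cap\{t\ne0\}$ in $X_1$. Then
$$\pi(Z_1)\subset Z,\qquad\mathcal I(Z_1)\cap U=\mathcal I(Z).$$

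The triple $(L_1,u,Z_1)$ satisfies the assumptions of Section 4, and its ideal $\mathfrak a$ is the principal ideal $\alpha C[u]$. Proposition 4.4 therefore gives
$$W:=\{w\in X_1\mid I_1(w)\supset\mathcal I(Z_1)+tU_1\}\ \subset\ Z_1\cap\{t=0\}.\tag{8}$$
The set $W$ is a union of orbits, and $\pi(W)\subset Z_0$.

Next, consider $A=C[y,v]$, whose only relation is $yv=t$. It is a chart for $(L,y)$, since
$$\theta_a(v)=-\alpha v,\qquad\theta_e(v)=-\alpha v^2,\qquad\mathfrak aA=\alpha yA.$$
Here $\mathfrak m=(\mathfrak c\otimes A)\oplus A(e\otimes1-a\otimes v)$. As $A[v^{-1}]=C[u,u^{-1}]$, the open sets $\{u\neq0\}\subset X_1$ and $\{v\ne0\}\subset X_A$ are identified. On them, $Z_1$ corresponds to $Z_A$.

For $s\in S$ with $t(s)=0$, let $\sigma_s\in S'$ be the point over $s$ where $y=v=0$. It satisfies the assumptions of Lemma 4.2, 2), with
$$\bar L_{\sigma_s}=L_s/ky,\qquad L'_{\sigma_s}=\mathfrak h_s/ky.$$
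For $x'=(s,f)\in X_0$, we write $x'_\infty=(\sigma_s,f)\in X_A$.

### 5.2. An equation for $u$

Since $x\notin Z$, we have $x_\infty\notin Z_A$. By Theorem 2.3 in rank $n-2$, there is $b\in I'(Z')$ with $b\notin I'(q(x_\infty))$. Write
$$\phi(b)=r_0+r_1v+\dots+r_Nv^N,\qquad r_i\in U.$$
By Lemma 4.2, 2), whenever $t(s)=0$,
$$\text{the image of $r_0$ in $U(L_s/ky)$ is }b(\sigma_s)\in U(\mathfrak h_s/ky).\tag{9}$$
Lemma 1.1, 2) and 4) then give $r_0\notin I(x)$.

By Proposition 4.3, $\phi(b)h\in\mathcal I(Z)$ for some nonzero $h\in C[y]$. The element $\phi(b)u^N$ lies in $U_1$, and
$$\phi(b)u^N\cdot t^Nh=\phi(b)hy^N\in\mathcal I(Z_1).$$
Applying (5) to $L_1$, we obtain
$$r_0u^N+r_1u^{N-1}+\dots+r_N\in\mathcal I(Z_1).\tag{10}$$

**Lemma 5.2.** *If $r\in U$ lies in $I_1(w)$ for all $w\in W$, then $r\in I(x)$.*

*Proof.* Consider the rings $R=U/\mathcal I(Z)\subset R_1=U_1/\mathcal I(Z_1)$. The space $\sum_{i\le j}Cu^i$ is $\operatorname{ad}L$-stable, so
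$$M_j:=\sum_{i\le j}Ru^i=\sum_{i\le j}u^iR.$$
These $R$-bimodules exhaust $R_1$; we set $M_{-1}=0$. Multiplying (10) on the right by $u^{j-N}$ gives $r_0u^j\in M_{j-1}$ for $j\ge N$. Hence $r_0M_j\subset M_{j-1}$ for $j\geq N$.

By (N), a power of $r$ lies in $tR_1$. Since $t$ is central, $r^m\in t^{N+1}M_j$ for some $m$ and $j$. As $tu=y$, we get
$$r_0^{\,j}r^m\in t^{N+1}M_N\subset tR.$$
Now $I(x)$ contains $\mathcal I(Z)$ and $t$, so it contains $r_0^{\,j}r^m$. Since $U/I(x)$ is a domain and $r_0\notin I(x)$, we get $r\in I(x)$. □

### 5.3. The exceptional fibers (end of proof of Proposition 5.1)

**Lemma 5.3.** *For every $w\in W$, either $I(Z_0)\subset I_1(w)$ or $r_0\in I_1(w)$.*

*Proof.* Let $w$ lie over $s$, so that $t(s)=0$. The image of $L_s$ in $L_{1,s}$ is $\bar{\mathfrak g}=L_s/ky$, and $L_{1,s}=\bar{\mathfrak g}\oplus ku$ as a vector space. Set $\bar{\mathfrak h}=\mathfrak h_s/ky$.

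If $\alpha(s)=0$, then $L_{1,s}$ is the product of $\bar{\mathfrak g}$ and $ku$. In this case $I_1(w)\cap U=I(\pi(w))\supset I(Z_0)$.

Assume now that $\alpha(s)\neq0$. For $(s,F)$ in the orbit of $w$, set
$$f=F|_{\bar{\mathfrak g}},\qquad\mathfrak n_F=\{\xi\in\bar{\mathfrak g}\mid F([\xi,u])=0\}.$$
Then $(s,f)\in Z_0$, and $\mathfrak n_F$ is a subalgebra of codimension 1 in $\bar{\mathfrak g}$. There are two cases.

(a) *For some $(s,F)$ in the orbit, $\bar{\mathfrak g}(f)\subset\mathfrak n_F$.* Let $\mathfrak p$ be a polarization of $f|_{\mathfrak n_F}$. By Lemma 1.1, 3), it is a polarization of $f$. The same statement, applied to $\mathfrak n_F\oplus ku\subset L_{1,s}$, shows that $\mathfrak p\oplus ku$ is a polarization of $F$.

Since $L_{1,s}/(\mathfrak p\oplus ku)=\bar{\mathfrak g}/\mathfrak p$, the restriction of $M(F,\mathfrak p\oplus ku)$ to $\bar{\mathfrak g}$ is $M(f,\mathfrak p)$. Therefore $I_1(w)\cap U=I(s,f)\supset I(Z_0)$.

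(b) *For every $(s,F)$ in the orbit, there is $\xi\in\bar{\mathfrak g}(f)\setminus\mathfrak n_F$.* Consider the algebraic subgroup of $G(L_{1,s})$ which preserves $\bar{\mathfrak g}$ and fixes $f$. Its Lie algebra contains $\operatorname{ad}\xi$, and $\xi\cdot F\ne0$. So the orbit of $F$ under this subgroup is dense in the line of all extensions of $f$ to $L_{1,s}$.

By (8), this line lies in $Z_1$. Passing to the coordinate $v=1/u$ and letting $v\to0$, we get $(s,f)_\infty\in Z_A$. Since $b\in I'(Z')$, it follows that
$$b(\sigma_s)\in I(F|_{\bar{\mathfrak h}})\quad\text{for all $(s,F)$ in the orbit of }w.$$

In the chain $\bar{\mathfrak h}\subset\bar{\mathfrak h}\oplus ku\subset L_{1,s}$, each term is an ideal of codimension 1 in the next. Indeed, $[\mathfrak h,u]\subset Cz$ and $[L_1,L_1]\subset\mathfrak h+Cu$. Moreover, every element of $G(\bar{\mathfrak h}\oplus ku)$ is the restriction of an element of $G(L_{1,s})$. Two applications of Lemma 1.1, 4) give $b(\sigma_s)\in I(F)$. By (9), this means that $r_0\in I_1(w)$. □

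Since $Z_0$ is $U$-closed and $x\notin Z_0$, there is $d\in I(Z_0)\setminus I(x)$. By Lemma 5.3, $r_0d$ lies in $I_1(w)$ for all $w\in W$. By Lemma 5.2, $r_0d\in I(x)$. This is impossible, as neither factor lies in $I(x)$. Proposition 5.1 is proved. □

## 6. Proofs of the main results

### 6.1. The induction (proof of Theorem 2.3)

We argue by induction on the rank $n$ and, for fixed $n$, on $\dim Z$, treating all families at once. The cases $n=0$, where $U=C$, and $Z=\emptyset$ are clear. By Subsection 1.3, we may assume that $Z$ and $S$ are irreducible and that $Z$ dominates $S$.

*Step 1: changes of base.* We may replace $S$ by the members of an affine open cover. We may also replace it by an irreducible variety $\tilde S$ which is projective, surjective and generically finite over $S$. Indeed, let $\tilde Z$ be an irreducible component of the preimage of $Z$ which maps onto $Z$. It is stable, dominates $\tilde S$, and has the same dimension as $Z$. If it is $U$-closed, then so is $Z$, by Proposition 3.1.

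The one-dimensional ideals of the Lie algebras $L_s/kz$ form a closed subset of the projective bundle of $L/Cz$. By Lie's theorem, this subset maps onto $S$. It therefore contains a variety $\tilde S$ as above. After passing to $\tilde S$ and to an open cover, $L$ has a basis containing $z$ and an element $y$ satisfying (2).

Next we blow up the nonzero ideals among
$$\lambda(L),\qquad\lambda(L)+\gamma(L),\qquad(\lambda\wedge\gamma)(\Lambda^2L).\tag{11}$$
After passing to an open cover again, these three ideals of $C$ are principal.

*Step 2: the case where $Z$ has no moving point.* Let $S''\subset S\times\mathbb A^1$ be the zero set of $\mathfrak a$. The quotient of $L\otimes k[S'']$ by $y\otimes1-z\otimes y$ is a family of rank $n-1$. Its variety $X''$ is the set of non-moving points of $X$, and its enveloping algebra is a quotient of $U$. By Lemma 1.1, 2), the ideals attached to a point of $X''$ in the two families correspond to each other.

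By induction on the rank, $I(Z)\not\subset I(x)$ for $x\in X''\setminus Z$. For $x\notin X''$, we have $\mathfrak a\subset I(Z)$, while $\mathfrak a\not\subset I(x)$ by (4). So $Z$ is $U$-closed.

*Step 3: the case where $Z$ has a moving point.* The moving points then form a dense open subset of $Z$, and $f(y)$ is nonconstant on their orbits. So $\mathfrak a\ne0$ and $\varpi(Z)$ is dense, as required in Section 4.

Let $x=(s,f)\notin Z$. We must show that $I(Z)\not\subset I(x)$, and for this we may shrink $S$ around $s$. By Lemma 1.2 and induction on $\dim Z$, it suffices to show that $\mathcal I(Z)\not\subset I(x)$. If $\mathfrak a$ is principal near $\varpi(x)$, this is Proposition 4.4. Suppose that it is not.

Then $\lambda\neq0$, because the second ideal in (11) is principal. Write $\lambda(L)=\alpha C$ and choose $a$ with $\lambda(a)=\alpha$. We have $L=\mathfrak h\oplus Ca$, where $\mathfrak h=\ker\lambda$. The third ideal in (11) is $\alpha\gamma(\mathfrak h)$, so $\gamma(\mathfrak h)=\delta C$ for some $\delta$. With $\beta=\gamma(a)$, we get
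$$\mathfrak a=(\alpha y+\beta,\ \delta).$$

The second ideal in (11) is $(\alpha,\beta,\delta)$. Dividing by a generator gives elements $\alpha',\beta',\delta'$ with no common zero. Since $\mathfrak a$ is not principal near $\varpi(x)$, we have
$$\delta\ne0,\qquad\delta'(s)=0,\qquad\alpha'(s)f(y)+\beta'(s)=0.$$
Hence $\alpha'(s)\ne0$, and after shrinking $S$ we may assume that $\alpha'$ is invertible.

Set $t=\delta/\alpha$, choose $e\in\mathfrak h$ with $\gamma(e)=\delta$, and let $\mathfrak c=\mathfrak h\cap\ker\gamma$. Replace $y$ by $y+(\beta/\alpha)z$. Then (7) holds and $x\in X_0$. The set $Z_0$ is $U$-closed, since $\dim Z_0<\dim Z$. Proposition 5.1 now gives $\mathcal I(Z)\not\subset I(x)$. □

### 6.2. Proof of Theorem 2.1

Apply Theorem 2.3 to $L=\mathfrak g\oplus kz$ over a point. Here $U=U(\mathfrak g)$ and $X=\mathfrak g^*$, and we obtain (1). Thus the image of a stable closed set $Z$ is the closed set of primitive ideals containing $I(Z)$. The continuous bijection of (P2) is therefore closed, hence a homeomorphism. □

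### 6.3. Proof of Corollary 2.2

First let the field be algebraically closed. Radical Poisson ideals of $S(\mathfrak g)$ correspond to closed subsets of $\mathfrak g^*/G(\mathfrak g)$. By the Nullstellensatz, semiprime ideals of $U(\mathfrak g)$ correspond to closed subsets of $\operatorname{Prim}U(\mathfrak g)$. Theorem 2.1 gives the isomorphism of ordered sets.

Over a general field, extend scalars to an algebraic closure. The isomorphism just obtained commutes with the Galois group, since the construction of $I(f)$ does. On both sides, ideals over the ground field correspond to Galois-stable ideals. This correspondence respects semiprimeness, because the radical of a Galois-stable ideal is Galois-stable and is nilpotent modulo that ideal. So the isomorphism descends.

In both ordered sets, the primes are the proper ideals which are not intersections of two strictly larger members. The closed subsets of each spectrum are the sets of primes containing a given member. Hence the isomorphism restricts to a homeomorphism of spectra. □

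## Appendix A. A result on centralizing bimodules

The following form of Nakayama's lemma is in the spirit of the theory of liberal extensions of Robson and Small ([RS]).

**Lemma A.1.** *Let $P$ be a prime ideal of a ring $R$. Let $M=Rm_1+\dots+Rm_l$ be an $R$-bimodule, where each $m_i$ commutes with $R$. If $QM\subset PM$ for some ideal $Q\not\subset P$, then the left annihilator of $M$ is not contained in $P$.*

*Proof.* We use induction on $l$, the case $l=0$ being clear. Note that $JM=MJ$ for every ideal $J$.

Let $M'=Rm_1+\dots+Rm_{l-1}$. Then $M/M'\simeq R/J$ for a two-sided ideal $J$. The hypothesis gives $Q\subset P+J$, so $J\not\subset P$. Since $JM\subset M'$, we have
$$QJM'\subset QMJ\subset PMJ=PJM\subset PM'.$$
As $QJ\not\subset P$, the induction hypothesis shows that the left annihilator $J'$ of $M'$ is not contained in $P$. The ideal $J'J$ annihilates $M$ and is not contained in $P$. □

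## References

[AET] A. Alekseev, B. Enriquez, C. Torossian, *Drinfeld associators, braid groups and explicit solutions of the Kashiwara–Vergne equations*, Publ. Math. IHÉS 112 (2010). Section numbers refer to arXiv:0903.4067.

[BGR] W. Borho, P. Gabriel, R. Rentschler, *Primideale in Einhüllenden auflösbarer Lie-Algebren*, Lecture Notes in Math. 357, Springer, 1973.

[C] N. Conze, *Espace des idéaux primitifs de l'algèbre enveloppante d'une algèbre de Lie nilpotente*, J. Algebra 34 (1975).

[Di1] J. Dixmier, *Représentations irréductibles des algèbres de Lie résolubles*, J. Math. Pures Appl. 45 (1966).

[Di2] J. Dixmier, *Enveloping algebras*, Grad. Stud. Math. 11, Amer. Math. Soc., 1996.

[G] K. R. Goodearl, *Semiclassical limits of quantized coordinate rings*, in: Advances in ring theory, Birkhäuser, 2010.

[LL] H. Leptin, J. Ludwig, *Unitary representation theory of exponential Lie groups*, de Gruyter, 1994.

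[M] O. Mathieu, *Bicontinuity of the Dixmier map*, J. Amer. Math. Soc. 4 (1991).

[MR] J. C. McConnell, J. C. Robson, *Noncommutative Noetherian rings*, Grad. Stud. Math. 30, Amer. Math. Soc., 2001.

[R] R. Rentschler, *L'injectivité de l'application de Dixmier pour les algèbres de Lie résolubles*, Invent. Math. 23 (1974).

[RS] J. C. Robson, L. W. Small, *Liberal extensions*, Proc. London Math. Soc. 42 (1981).
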